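\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\size}{size}

\title{A characterization of space-filling SLE$_{\kappa'}$ on Liouville quantum gravity\\ for all $\kappa'>4$, with no Markov hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gwynne and Miller characterized space-filling SLE$_{\kappa'}$ on a Liouville quantum gravity (LQG) cone, for $\kappa'\in(4,8)$, by three properties: its boundary length process is a Brownian motion, its future is a quantum wedge, and its past and future are independent. We prove that the first two properties suffice, and that they do so for every $\kappa'>4$. Only the law of the future at each single time is used. The ambient surface need not be assumed to be a quantum cone, and the weight of the wedge and the covariance of the Brownian motion need not be prescribed. The proof shows that the homeomorphism relating the given curve to SLE is quasiconformal, and then that it is conformal.
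\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\gamma\in(0,2)$ and $\kappa'=16/\gamma^2$. The mating-of-trees theorem of Duplantier, Miller and Sheffield~\cite{DMS} concerns a whole-plane space-filling SLE$_{\kappa'}$ curve $\eta$, drawn on an independent $\gamma$-quantum cone and parameterized by quantum area. Together with~\cite{GHMS}, it gives the following.
\begin{enumerate}[(A)]
\item For each $t$, the surface $\eta([t,\infty))$ is a $\frac{3\gamma}{2}$-quantum wedge, that is, a wedge of weight $2-\gamma^2/2$.
\item The left and right boundary lengths form a Brownian motion $Z$ with correlation $-\cos(\pi\gamma^2/4)$. The curve has the topology of the peanosphere built from $Z$.
\item For each $t$, the curve-decorated past and future surfaces are independent.
\end{enumerate}

Gwynne and Miller~\cite[Theorems~1.1 and~2.4]{GM} proved a converse for $\kappa'\in(4,8)$: a curve on a $\gamma$-quantum cone which satisfies (A), (B) and a version of (C) is an independent SLE. This is the continuum input to their proof that percolation on random quadrangulations converges to SLE$_6$. Their argument exchanges short pieces of the given curve for pieces of SLE. It needs (C) to preserve the law of the surface during the exchanges. It needs $\kappa'<8$ so that the exchanges take place along a curve of zero area.

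Several other uniqueness results are related to this one. By~\cite[Theorem~1.11]{DMS}, $Z$ determines the SLE-decorated cone, but this does not exclude embeddings of the peanosphere with other laws. McEnteggart, Miller and Qian~\cite{MMQ} proved uniqueness of conformal welding within a class of regular non-space-filling curves. Kavvadias, Miller and Schoug~\cite{KMS2} proved that SLE$_{\kappa'}$ is conformally removable for some $\kappa'\in(4,8)$, while Liu and Zhuang~\cite{LZ} showed that it is not removable for $\kappa'$ near $8$. These last three works concern maps which are already conformal off a curve. For $\kappa'\geq8$, properties (A)--(C) do not directly provide any open set on which the comparison map is conformal.

\subsection{Main result}

We show that (C) can be deleted, for the whole range of $\kappa'$.

\begin{thm}[Informal version]\label{thm-intro}
Let $\gamma\in(0,2)$ and $\kappa'=16/\gamma^2\in(4,\infty)$. Let $\wt h$ be a random field on $\C$, and let $\wt\eta$ be a random space-filling curve parameterized by $\gamma$-quantum area with respect to $\wt h$. If $(\wt h,\wt\eta)$ satisfies \textup{(A)} and \textup{(B)}, then as a curve-decorated quantum surface it is a $\gamma$-quantum cone with an independent whole-plane space-filling SLE$_{\kappa'}$.
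\end{thm}

Nothing is assumed about the joint law of the futures at two different times, or about how a future depends on the past. The precise version, Theorem~\ref{thm-main}, allows wedges of any fixed weight and a Brownian motion with any non-degenerate covariance, and concludes that these parameters take their mating-of-trees values. It contains~\cite[Theorem~2.4]{GM}. We do not revisit the chordal and metric variants in~\cite{GM}.

\subsection{Outline}

Let $\eta$ be the SLE determined by $Z$, and let $\Phi$ be the homeomorphism with $\wt\eta=\Phi\circ\eta$. Since the coupling is arbitrary, each probabilistic estimate below concerns a single object whose law is known. The estimates are then combined deterministically.

Section~\ref{sec-prelim} contains background and the precise theorem. Section~\ref{sec-area} treats the LQG area measure. There we show that a quasiconformal map between two LQG measures is conformal, by blowing up at a point of differentiability as in Mostow rigidity.

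In Section~\ref{sec-arcs} we bound Euclidean diameters of boundary arcs in terms of quantities intrinsic to the wedge. The use of quantum areas to control a uniformizing map appears in~\cite{KMS1}. In Section~\ref{sec-sparse} we deduce that sets of dimension less than two, in either embedding, can be neglected. Sums of diameters serve a similar purpose in~\cite{GM,MMQ}.

In Section~\ref{sec-porous} we show that every remaining point lies, at a positive fraction of scales, in a curve segment which is well shaped in both embeddings. This uses mean porosity in the manner of Koskela and Rohde~\cite{KR}. Averaging over scales then proves that $\Phi$ is quasiconformal. The principle that control at some of the scales suffices is due to Heinonen and Koskela~\cite{HK}; see also~\cite{N,KMS2}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Basic notation}

We write $B_r(A)$ for the open Euclidean $r$-neighborhood of a point or set $A$, and $|A|$ for Lebesgue measure in $\R$ or $\C$. The relation $a\preceq b$ means $a\leq Cb$ for a constant $C$ independent of the scales under consideration. The constants $c,C$ may change from line to line.

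\begin{defn}
A sequence $(A_n)$ of subsets of a bounded set in $\C$ is \emph{sparse} if there are $c>0$ and $\rho_n\to0$ such that $|B_{\rho_n}(A_n)|\leq\rho_n^c$ for all large $n$.
\end{defn}

\subsection{Liouville quantum gravity surfaces}

An \emph{LQG measure} with parameter $\gamma$ is the area measure $\mu_g$ of a field $g$ which is locally a whole-plane Gaussian free field (GFF) plus a random continuous function. We use the following facts; see~\cite{DS,BP} for the first.
\begin{enumerate}
\item[(G1)] For a whole-plane GFF with zero average on the unit circle and $p\in(-\infty,4/\gamma^2)$, the mass of a ball has a finite $p$th moment. Locally uniformly in $z$,
\[
\E[\mu_g(B_\rho(z))^p]\leq\rho^{p(2+\gamma^2/2)-p^2\gamma^2/2+o(1)}\qquad\text{as }\rho\to0 .
\]
There are deterministic $c,C>0$ such that any LQG measure a.s.\ satisfies $\rho^C\leq\mu_g(B_\rho(z))\leq\rho^c$ for small $\rho$, locally uniformly in $z$. For a free-boundary GFF, the quantum length of a boundary interval has all negative moments.
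\item[(G2)] An LQG measure a.s.\ determines its field~\cite[Theorem~1.1]{BSS}.
\end{enumerate}

We next recall the wedge of weight $W>0$ from~\cite[Section~4]{DMS}. Each of its components is parameterized by the strip $\cS=\R\times(0,\pi)$, with field $g(w)=X_{\operatorname{Re}w}+g^\dagger(w)$. Here $g^\dagger$ is the lateral part of a free-boundary GFF. It is stationary under horizontal translations and independent of $X$. Put $\mathfrak a=|W/\gamma-\gamma/2|$, and let $X^-$ be $\sqrt2B_t-\mathfrak at$ conditioned to stay negative. By~\cite{RP}, $X^-=-|\mathbf B|$, where $\mathbf B$ is a three-dimensional Brownian motion of variance $2$ with a drift of magnitude $\mathfrak a$.

If $W\geq\gamma^2/2$, the wedge is \emph{thick}. It has one component, with its tip at $-\infty$. The process $(X_{-t})_{t\geq0}$ is a copy of $X^-$, and $(X_t)_{t\geq 0}$ is an independent copy of $\sqrt2B_t+\mathfrak at$. Re-centering $X$ at the first hitting time of any level preserves its law.

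If $W<\gamma^2/2$, the wedge is \emph{thin}. Its components, called beads, form a Poisson point process indexed by a local time. Under the intensity measure, the maximum $x$ of $X$ is distributed as a multiple of $e^{-\alpha\gamma x}dx$, where $\alpha=\frac12-W/\gamma^2\in(0,\frac12)$. The processes $(X_{\pm t}-x)_{t\geq0}$ are independent copies of $X^-$. The areas of the beads are the jumps of an $\alpha$-stable subordinator. Given the areas, the beads rescaled to unit area are i.i.d.

\begin{lem}\label{lem-radial}
Let $X_i^*$ and $\omega_i$ be the maximum and the oscillation of $X$ on $[i-2,i+3]$. For all $c,C>0$, the sum $\sum_i\exp(cX_i^*+C\omega_i)$ has finite moments of all orders. Here $i$ runs over $\Z$ for a bead with maximum $0$, and over the non-positive integers for a thick wedge.
\end{lem}
\begin{proof}
Consider one copy of $X^-=-|\mathbf B|$. After re-indexing and omitting finitely many terms, the $i$th term is at most $e^{-c|\mathbf B_i|}$ times a function of the increments of $\mathbf B$ on $[i,i+5]$ which has all moments. The density of $\mathbf B_i$ is $O(i^{-3/2})$, so $\E\sum_ie^{-c|\mathbf B_i|}$ is bounded uniformly in the starting point. Split the sum according to $i$ modulo $5$, expand a power of each part, and apply the Markov property repeatedly.
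\end{proof}

\begin{lem}\label{lem-decouple}
Let $I_1,\dots,I_m$ be intervals at mutual distance at least $\tau$, and put $q(\tau)=(1+e^{-\tau})/(1-e^{-\tau})$.
\begin{enumerate}[\upshape(i)]
\item If $F_i\geq0$ depends only on $g^\dagger$ over $I_i$, then $\E\prod F_i\leq\prod\|F_i\|_{q(\tau)}$. The same holds if $F_i$ depends only on the restriction of a whole-plane GFF to $\{\log|z|\in I_i\}$, viewed modulo additive constant.
\item Let $\tau\geq1$, and consider a whole-plane GFF modulo a global multiple of a fixed number. If $E_i$ is an event of probability at most $\ep$ determined by its restriction to $\{\log|z|\in I_i\}$, then $\P[\bigcap E_i]\leq(C\ep^{1/3})^m$.
\end{enumerate}
\end{lem}
\begin{proof}
The Fourier modes of the lateral field are independent stationary Ornstein--Uhlenbeck processes with rates at least $1$. In the planar case, the radial increments over the $I_i$ are independent of each other and of the lateral field. Number the intervals from left to right. Linear functionals $G_i,G_j$ of the data over $I_i,I_j$ then have correlation at most $e^{-\tau|i-j|}$. Hence $\operatorname{Var}\sum G_i\leq q(\tau)\sum\operatorname{Var}G_i$. By~\cite[Theorem~1]{CDP}, whenever the covariance of a family of jointly Gaussian vectors is at most $q$ times its block diagonal, one has $\E\prod F_i\leq\prod\|F_i\|_q$. Finite-dimensional approximation gives (i).

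For (ii), condition on the field in each annulus modulo additive constant. What remains is one circle average for each annulus, with values in a circle. The radial increments across the gaps are independent of the conditioning, so these $m$ values have joint density at most $C^m$ with respect to the uniform law. Apply (i) to the probability $F_i\in[0,1]$ of $E_i$ when its circle average is resampled uniformly, and use $q(1)<3$.
\end{proof}

\subsection{Space-filling SLE and the peanosphere}\label{sec-peano}

Let $Z=(L,R)$ be a centered two-sided planar Brownian motion with non-degenerate covariance. Its correlation equals $-\cos(\pi\gamma_0^2/4)$ for a unique $\gamma_0\in(0,2)$. By~\cite[Theorems~1.9 and~1.11]{DMS} and~\cite{GHMS}, suitable constant multiples of $L$ and $R$ are the boundary length processes of a space-filling SLE$_{16/\gamma_0^2}$ curve $\eta$ on an independent $\gamma_0$-quantum cone $(\C,h,0,\infty)$. We use the circle average embedding. Then $\mu:=\mu_h$ is the image of Lebesgue measure under $\eta$, and it is an LQG measure on $\C\setminus\{0\}$.

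A \emph{bead of $s$} is a component of the interior of $\eta([s,\infty))$. A \emph{cut time of $s$} is a time $t\geq s$ at which both $L$ and $R$ equal their minima over $[s,t]$. We need four facts. For the first two see~\cite{DMS,GHS} and~\cite[Section~2.3 and Lemma~3.2]{GM}.
\begin{enumerate}
\item[(P1)] The curve $\eta$ is continuous and onto, and tends to $\infty$ as $t\to\pm\infty$. Call $t,t'$ \emph{$L$-related} if $L_t=L_{t'}$ is the minimum of $L$ between them, and similarly for $R$. Two times have the same image if and only if they are joined by a finite chain of such relations.
\item[(P2)] Let $s<t$ be rational. The boundary of $\eta([s,t])$ is covered by the left and right boundary arcs of $\eta([s,\infty))$ and of $\eta([t,\infty))$ which start at the tips and have lengths equal to the oscillations of $L$ and $R$ on $[s,t]$. If $\gamma_0\leq\sqrt2$, then $s$ has one bead. If $\gamma_0>\sqrt2$, the cut times of $s$ accumulate at $s$, and the closures of the beads are the images of the intervals between consecutive cut times. We call these \emph{bead intervals}.
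\item[(P3)] For each $\zeta>0$ and each bounded set, a.s.\ for all small $r$, every segment of $\eta$ in that set with diameter at least $r$ contains a ball of radius $r^{1+\zeta}$~\cite[Proposition~3.4]{GHM}.
\item[(P4)] Modulo parameterization, $\eta$ is a function of a whole-plane GFF $h^{\rm IG}$, defined modulo a global multiple of a constant and independent of $h$. This construction is invariant under translation and scaling. A fixed point $w$ is a.s.\ hit at a single time $t_w$, and $\eta([t_w,\infty))$ is bounded by two flow lines from $w$. The restriction of $h^{\rm IG}$ to $B_{3r}(w)$ determines $\eta$ from $t_w$ until it leaves $B_r(w)$, and the flow lines until they leave $B_{2r}(w)$. See~\cite{MS} and~\cite[Section~2]{GMS}.
\end{enumerate}
Since $\eta$ is parameterized by area, an open subset of $\eta(I)$, for a closed interval $I$, is visited only during $I$.

\subsection{Precise form of the characterization}

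\begin{thm}\label{thm-main}
Let $\gamma\in(0,2)$ and $W>0$, and let $Z,\eta,\mu$ be as in Section~\ref{sec-peano}. Let $\Phi$ be a random orientation-preserving homeomorphism of $\C$, coupled with them in any way. Put $\wt\eta=\Phi\circ\eta$ and $\wt\mu=\Phi_*\mu$.

Assume that for each rational $s$ there are a $\gamma$-LQG wedge of weight $W$ and conformal maps from its components onto the components of the interior of $\wt\eta([s,\infty))$, taken in order, with the following properties.
\begin{enumerate}
\item \textup{(Area)} The maps send the area measure of the wedge to $\wt\mu$.
\item \textup{(Length)} The maps extend continuously to the boundary. They send the point at quantum length $\ell$ from the tip along the left boundary to $\wt\eta(\inf\{t\geq s:L_t=L_s-\ell\})$, and likewise on the right with $R$.
\end{enumerate}
Then $\Phi$ is a.s.\ a complex affine map. Moreover $\gamma=\gamma_0$, $W=2-\gamma^2/2$, and $Z$ is the boundary length process of $(h,\eta)$. Each of the wedges agrees as a quantum surface with the corresponding future of $(h,\eta)$.
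\end{thm}

If $\Phi$ reverses orientation, the theorem applies to $\overline\Phi$. In~\cite[Theorem~2.4]{GM}, the second hypothesis provides $\Phi$ and the matching of lengths, and the statement about the law of the future provides the wedge. None of the independence statements there is needed.

Counting components shows that the wedges are thick exactly when $\gamma_0\leq\sqrt2$. We call this the \emph{thick case}, and $\gamma_0>\sqrt2$ the \emph{thin case}. The curve $\eta$ itself satisfies the hypotheses, with its own parameters and with constant factors in the lengths.

\section{Estimates for the area measure}\label{sec-area}

In this section we show that an LQG measure is evenly spread at most scales around most points. We also prove the rigidity statement which ends the argument.

\subsection{Regular scales}

For a measure $\mu$ and a small $\theta\in(0,1/2)$, set
\[
m(z,r)=\inf\Big\{\mu(B_\rho(x))\Big(\frac r{8\rho}\Big)^{1/\theta}:\ \frac r4\leq|x-z|\leq2r,\ \rho\leq\frac r8\Big\},\qquad K(z,r)=\frac{\mu(B_{20r}(z))}{m(z,r)} .
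\]
Note that $m(z,r)\leq\mu(B_{r/2}(z))$. For the GFF, (G1) and a sum over dyadic balls show that $1/m(0,1)$ has any prescribed moment once $\theta$ is small. We can therefore fix $\theta$ and $p_0>1$ such that, for both parameters $\gamma$ and $\gamma_0$, we have $\E[K(0,1)^{p_0}]<\infty$. We also take $\theta$ so small that, a.s.\ and locally uniformly in $z$,
\begin{equation}\label{eq-m-lower}
m(z,r)\geq(r/8)^{1/\theta}\quad\text{for small }r .
\end{equation}
For the GFF the law of $K(z,r)$ does not depend on $(z,r)$. Adding a continuous function changes $K(z,r)$ by a factor tending to $1$ as $r\to0$. By Markov's inequality and Borel--Cantelli, an LQG measure a.s.\ satisfies, for each compact $O$ in its domain,
\begin{equation}\label{eq-K}
\int_OK(z,2^{-j})^{p_0}\,dz\preceq j^2\quad\text{for large }j .
\end{equation}

\begin{defn}
A number $x$ is \emph{$M_0$-regular at $z$} if there are a dyadic $r$ and a point $z'$ with $|z-z'|\leq r/4$ such that
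\[
2^{-x}/M_0\leq m(z',r)\leq\mu(B_{20r}(z'))\leq M_02^{-x}.
\]
For $\mu=\mu_h$, we call $x$ \emph{$(M_0,c_0)$-rich at $z$} if $(z',r)$ can be chosen so that, in addition, the following event $F(z',r)$ occurs. Put $w=z'+r$. Between the time $t_w$ and the next exit of $\eta$ from $B_{r/4}(w)$ there are four intervals $I_1<I_2<I_3<I_4$ such that each $\eta(I_i)$ contains a ball of radius $c_0r$. In the thin case, each $\eta(I_i)$ is also required to be the closure of a bead of $t_w$.
\end{defn}

\begin{lem}\label{lem-regular}
For each $\delta>0$ there are deterministic $M_0\geq2$ and $c_0\in(0,1/8)$ such that a.s.\ the following holds, for an LQG measure with parameter $\gamma$ or $\gamma_0$ and each compact $O$ in its domain. The sets
\[
\big\{z\in O:\ |\{x\in[0,n]:x\text{ is not $M_0$-regular at }z\}|>\delta n\big\}
\]
form a sparse sequence. For $\mu_h$ the same is true with ``rich'' in place of ``regular''.
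\end{lem}
\begin{proof}
Fix $z'$. With $r=2^{-j}$, put
\[
x_j=-\log_2\mu(B_r(z')),\qquad H_j=\log_2\Big(1+\frac{\mu(B_{20r}(z')\setminus B_{r/2}(z'))}{m(z',r)}\Big).
\]
Then $0\leq x_{j+1}-x_j\leq H_j$. If $H_j\leq M$ and $x_{j+1}-x_j\geq1/M$, then
\[
m(z',r)\geq2^{-M}(1-2^{-1/M})2^{-x_j},\qquad\mu(B_{20r}(z'))\leq(1+2^M)2^{-x_j}.
\]
In this case every $x\in[x_j,x_{j+1}]$ is $M_0$-regular at all points within $r/4$ of $z'$, for some $M_0=M_0(M)$. By (G1) there is a deterministic integer $C$ with $x_{Cn}\geq n$ for large $n$. So the set of remaining $x\in[0,n]$ has measure at most
\begin{equation}\label{eq-irregular}
O(1)+\frac{Cn}M+\sum_{j\leq Cn}H_j1_{\{H_j>M\}} ,
\end{equation}
where the $O(1)$ accounts for finitely many initial scales and is locally uniform in $z'$.

Adding a continuous function changes $H_j$ by at most $1$ for large $j$, so it suffices to estimate the last sum for the GFF. There $H_j$ depends only on the field, modulo constants, in the annulus with radii $r/8$ and $20r$, and $\E[2^{H_j}]<\infty$. H\"older's inequality over the residues of $j$ modulo $10$ and Lemma~\ref{lem-decouple}(i) give
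\[
\E\Big[2^{\frac1{30}\sum_{j\leq Cn}H_j1_{\{H_j>M\}}}\Big]\leq\E\Big[2^{H_01_{\{H_0>M\}}}\Big]^{Cn/30}.
\]
The expectation on the right tends to $1$ as $M\to\infty$. So for large $M$, the last two terms of~\eqref{eq-irregular} total at most $\delta n/2$, except with probability $e^{-cn}$.

For richness we lose at most $M$ more for each $j$ at which $F(z',2^{-j})$ fails. By (P4), this event is determined by $h^{\rm IG}$ in the annulus with radii $r/4$ and $2r$, since the beads in question are pockets enclosed by the stopped flow lines. By (P2) and (P3), its probability tends to $1$ as $c_0\to0$. Apply Lemma~\ref{lem-decouple}(ii) and a union bound over sets of scales. For small $c_0$ there are then at most $\delta n/(4M)$ failures, except with probability $e^{-cn}$.

Finally let $z'$ range over the points of $2^{-Cn-3}\Z^2$ near $O$. Almost surely, for large $n$, the proportion of these points at which one of the above bounds fails is at most $e^{-cn/2}$. This gives sparseness with $\rho_n=2^{-Cn}$.
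\end{proof}

\begin{lem}\label{lem-few-times}
In the thick case, a.s.\ the following holds for each compact $O\subset\C\setminus\{0\}$. If $E_n$ is a union of at most $2^{0.61n}$ intervals of length $2^{-n}$, then the sequence $O\cap\eta(E_n)$ is sparse.
\end{lem}
\begin{proof}
Put $\ep=2^{-n}$ and $r=\ep^{0.32}$. The intervals whose images have diameter at most $2r$ contribute $O(\ep^{0.03})$ to the area of the $r$-neighborhood. Put $\rho=r^{1.0001}/2$. By (P3), each point of $O$ in one of the other images is within $2r$ of a ball of radius $\rho$, centered in $\rho\Z^2$, with mass at most $\ep\leq\rho^{3.1}$.

Since $\gamma_0^2\leq2$, (G1) with $p=-1/20$ shows that a given ball is this light with probability at most $\rho^{1/400+o(1)}$. The $3r$-neighborhoods of all such balls near $O$ have expected total area at most $r^2\rho^{-2+1/400+o(1)}\leq r^{1/500}$. Apply Markov's inequality and Borel--Cantelli.
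\end{proof}

\subsection{Quasiconformal maps between LQG measures}

\begin{prop}\label{prop-rigid}
Let $\mu$ and $\wt\mu$ be LQG measures with parameters $\gamma_0$ and $\gamma$, coupled in any way. Almost surely, every quasiconformal map $\Phi$ between open subsets of their domains which sends $\mu$ to $\wt\mu$ is conformal, and no such map exists unless $\gamma=\gamma_0$.
\end{prop}
\begin{proof}
Consider measures on $\C$ of full support modulo multiplicative constants. Give them the vague topology, after normalizing by the integral of a fixed bump function. Let $\mathsf P_\gamma$ be the law on this space of the area measure of a whole-plane GFF. The scaling flow of the GFF modulo constants is ergodic. By Birkhoff's and Fubini's theorems, a.s.\ for Lebesgue-a.e.\ $z$,
\[
\frac1T\int_0^T\delta_{\mu(z+e^{-u}\,\cdot)}\,du\longrightarrow\mathsf P_{\gamma_0}.
\]
An added continuous function does not affect this limit. The same holds for $\wt\mu$, with limit $\mathsf P_\gamma$.

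A quasiconformal map preserves null sets in both directions and has an invertible derivative almost everywhere~\cite{LV}. Choose a point $z$ with invertible derivative $A$ such that the two limits hold at $z$ and at $\Phi(z)$. The rescalings of $\Phi$ at $z$ and their inverses converge locally uniformly to $A$ and $A^{-1}$. Hence $A_*\mathsf P_{\gamma_0}=\mathsf P_\gamma$.

For $\phi\in C_c^\infty(\C)$, let $e^\phi\mathsf P_\gamma$ be the law of a sample multiplied by $e^\phi$. By (G2), its total variation distance from $\mathsf P_\gamma$ equals the distance between the laws of the GFF and of its shift by $\phi/\gamma$, both modulo constants. By the Cameron--Martin formula, this is a universal, strictly increasing function of $\|\nabla\phi\|_2/\gamma$. Since $A_*(e^{\phi\circ A}\mathsf P_{\gamma_0})=e^\phi\mathsf P_\gamma$, we get
\[
\|\nabla(\phi\circ A)\|_2/\gamma_0=\|\nabla\phi\|_2/\gamma\qquad\text{for all }\phi .
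\]
Let $\sigma_1,\sigma_2$ be the singular values of $A$. Taking $\phi$ very elongated along either principal axis gives $\sigma_1/\sigma_2=\gamma_0^2/\gamma^2=\sigma_2/\sigma_1$. So $\gamma=\gamma_0$ and $A$ is a similarity. This holds at almost every $z$, so $\Phi$ is conformal.
\end{proof}

\section{Boundary arcs of quantum wedges}\label{sec-arcs}

In this section we define an intrinsic size for boundary arcs and estimate it in two ways. The first estimate is slightly lossy but fails with very small probability. The second is sharp up to a constant but holds only at a positive fraction of scales.

\subsection{The size of an arc}

Let $d(w)$ be the distance from $w\in\cS$ to $\partial\cS$. For $N\geq100$ and an arc $\Gamma$ of $\partial\cS$, set
\[
a_N(w)=\min_{|w'-w|\leq d(w)/100}\mu_g\big(B_{d(w)/N}(w')\big),\qquad
\size_N(\Gamma)=\sup_{x,y\in\Gamma}\ \inf_{\pi:x\to y}\int_\pi a_N(w)^\theta\frac{|dw|}{d(w)} ,
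\]
where $\pi$ runs over paths in $\cS$.

\begin{lem}\label{lem-koebe}
Let $f$ be a conformal map on $\cS$, continuous up to the boundary, which sends $\mu_g$ to the restriction of a measure $\mu$. Then for all $z$ and $r$,
\[
\big|\{|f(x)-z|:x\in\Gamma\}\cap[r/2,r]\big|\leq Nr\,\frac{\size_N(\Gamma)}{m(z,r)^\theta}.
\]
\end{lem}
\begin{proof}
We may assume that $f(\Gamma)$ meets $\overline{B_r(z)}$. Let $w$ satisfy $r/2\leq|f(w)-z|\leq r$, and put $b=d(w)|f'(w)|$. The Koebe quarter theorem gives $b\leq8r$. If $|w'-w|\leq d(w)/100$, the distortion theorem gives $|f(w')-f(w)|\leq r/10$ and $|f'(w')|\geq|f'(w)|/2$. So $f(B_{d(w)/N}(w'))$ contains a ball of radius $b/(8N)$ which is admissible in the definition of $m(z,r)$. Therefore $a_N(w)\geq m(z,r)(b/(Nr))^{1/\theta}$, that is,
\[
|f'(w)|\leq\frac{Nr}{m(z,r)^\theta}\,\frac{a_N(w)^\theta}{d(w)}.
\]
Integrate this over the part of a path $\pi$ which is mapped into the annulus.
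\end{proof}

Fix $p$ with $\frac12<p<\min\{1,2/\gamma^2\}$, and $\beta>0$ with $\beta p<(2p-1)(1-p\gamma^2/2)$. Write $\nu$ for quantum length, and use a dagger for quantities computed with $g^\dagger$. For $\beta'>0$ define the stationary processes
\[
V(x)=\sup_wd(w)^{-\beta}\mu^\dagger(B_{d(w)/2}(w)),\qquad U(x)=\sup_{w,J}d(w)^{\beta'}\frac{a_N^\dagger(w)}{\nu^\dagger(J)^2}.
\]
Here $\operatorname{Re}w\in[x,x+1]$, and $J$ is any boundary interval of length $d(w)$ containing a boundary point nearest to $w$.

\begin{lem}\label{lem-lateral}
We have $\E[V(0)^p]<\infty$. For all $\beta',u>0$, we have $\E[U(0)^u]<\infty$ if $N$ is large enough.
\end{lem}
\begin{proof}
We may replace $g^\dagger$ by the free-boundary GFF, because its radial part is independent of $g^\dagger$ and is bounded by $1$ on $[-2,3]$ with positive probability.

There are $O(2^j)$ relevant Whitney squares of side $2^{-j}$. The semicircle average at that scale has variance $2j\log2+O(1)$. By scaling, and since $p<1$, the mass of each square has $p$th moment $O(2^{-j(p(2+\gamma^2/2)-p^2\gamma^2)})$. Now
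\[
p(2+\gamma^2/2)-p^2\gamma^2-1=(2p-1)(1-p\gamma^2/2)>\beta p ,
\]
so summing over the squares proves the first claim.

The ratio $a_N(w)/\nu(J)^2$ is unchanged by rescaling and by adding a constant to the field. We claim that its supremum over one Whitney square has bounded $u$th moment, uniformly over the squares, if $N$ is large. Assume that $u$ is an integer, and rescale the square to unit size. Each $J$ contains one of boundedly many fixed intervals, whose lengths have all negative moments. Each $B_{d(w)/100}(w)$ contains one of boundedly many fixed balls. In such a ball choose $u+1$ disjoint discs. By the Markov property of the GFF, the concentric discs of half the radius have masses at most $e^{\gamma G}Y_i$, where $G$ has Gaussian tails and the $Y_i$ are independent with bounded means. Since $\P[\min_iY_i>y]\preceq y^{-u-1}$, H\"older's inequality proves the claim. We may assume $\beta'u>1$, and then the sum over the squares converges.
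\end{proof}

\subsection{An estimate for all short arcs}

\begin{lem}\label{lem-crude}
For each $\zeta>0$ there is an $N$ such that, for each $A>0$ and with $\ep=2^{-n}$, the following holds with probability $1-O(\ep^2)$. We have $\size_N(\Gamma)\leq\ep^{\theta(1-\zeta)}$ for every arc $\Gamma$ of quantum length at most $n^2\sqrt\ep$ which starts at the tip (thick wedge), or which lies on a bead contained in the first $A$ units of area (thin wedge).
\end{lem}
\begin{proof}
Let $x<y$ lie on an arc of quantum length at most $\ell$. Join them by the path which moves vertically to distance $\min\{y-x,1\}$ from the boundary, then horizontally, then back. For each $w$ on this path there is an admissible $J\subset[x,y]$. So if $\operatorname{Re}w\in[i,i+1]$, then
\[
a_N(w)\leq e^{\gamma\omega_i}U(i)d(w)^{-\beta'}\ell^2\qquad\text{and}\qquad a_N(w)\leq e^{\gamma X_i^*}V(i)d(w)^\beta .
\]
Take the geometric mean with weights $1-\zeta'$ and $\zeta'$, and choose $\beta'=\beta\zeta'/2$. The resulting power of $d(w)$ is positive, so
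\[
\size_N(\Gamma)\preceq\ell^{2\theta(1-\zeta')}\,\Xi,\qquad\Xi=\sum_ie^{\theta\gamma(\omega_i+\zeta'X_i^*)}U(i)^{\theta(1-\zeta')}V(i)^{\theta\zeta'}.
\]
For $\zeta'<\zeta/4$ it is thus enough to show that $\Xi\leq\ep^{-\theta\zeta/2}$.

Consider the two settings of Lemma~\ref{lem-radial}. Minkowski's inequality given $X$ and Lemmas~\ref{lem-radial} and~\ref{lem-lateral} show that $\Xi$ has a finite moment of order $1/(2\theta\zeta')$ when $N$ is large. Here we use $p>1/2$.

For a thick wedge, the arcs in question lie in $\{\operatorname{Re}w\leq0\}$ except with probability $O(\ep^2)$, because the lengths over $[-1,0]$ have all negative moments. Markov's inequality finishes the proof if $\zeta'$ is small.

For a thin wedge, a bead with maximum $x$ has $\Xi=e^{\theta\gamma\zeta'x}\Xi_0$, where $\Xi_0$ is the value for maximum $0$. The beads with $\Xi>\ep^{-\theta\zeta/2}$ therefore have intensity a constant times
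\[
\E\big[\Xi_0^{\alpha/(\theta\zeta')}\big]\,\ep^{\alpha\zeta/(2\zeta')}.
\]
Since $\alpha<1/2$, this is $O(\ep^3)$ for small $\zeta'$. Finally, a bead of area greater than $A$ appears before local time $n^2$, except with probability $e^{-cn^2}$.
\end{proof}

\subsection{An estimate at a positive fraction of scales}

Let $\Lambda=2^\lambda$ for a large integer $\lambda$. Given $M_1,M\geq1$, call a level $k$ \emph{clear} for the wedge if each of the following arcs satisfies $\size_{100}\leq M\Lambda^{-\theta k}$.
\begin{itemize}
\item Thick wedge: the two arcs from the tip of quantum length $M_1\Lambda^{-k/2}$.
\item Thin wedge: both sides of every bead which has area at least $\Lambda^{-k}/M_1$ and is contained in the first $\Lambda^{-k}$ units of area.
\end{itemize}

\begin{lem}\label{lem-clear}
For every sufficiently large $\Lambda$ and every $M_1$ there is an $M$ such that the following holds for large $n$. The probability that fewer than $n/10$ of the levels $1,\dots,n$ are clear is at most $\Lambda^{-0.4n}$ for a thick wedge, and at most $\Lambda^{-2n}$ for a thin wedge.
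\end{lem}
\begin{proof}
\textit{Step 1: thin wedges.} Condition on the areas. At most $M_1n$ beads are involved, each at no more than $C=C(M_1)$ levels. By Lemmas~\ref{lem-radial} and~\ref{lem-lateral}, the sides of a bead have finite size. The events that a side has size greater than $M(\text{area})^\theta$ are independent for different beads, and have a common probability $\ep_M$ which tends to $0$ as $M\to\infty$. So the probability that at least half of the levels are not clear is at most $2^{M_1n}\ep_M^{n/(2C)}$. This suffices.

\medskip\noindent\textit{Step 2: blocks of a thick wedge.} Choose $\zeta>0$ small and $\tau>4$ large so that
\[
\xi:=p(1-\zeta)/q(\tau-3)>1/2 .
\]
Let $T_k$ be the first time at which $e^{\gamma X}=\Lambda^{-k}$. Block $k$ is the interval $[T_{k+1},T_k]$, and the increments of $X$ on different blocks are i.i.d. Call a block \emph{short} if its length is less than $\tau$. This has probability at most $e^{-c(\log\Lambda)^2}$. So for large $\Lambda$, at most $n/100$ of the blocks $1,\dots,n$ are short, except with probability $\Lambda^{-n}$.

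Let $X_{k,i}$ be the maximum of $X$ on the part of block $k$ in $[T_{k+1}+i-2,T_{k+1}+i+1]$. Let $\nu_k$ be the smaller of the two boundary lengths over $[T_{k+1},T_{k+1}+1]$. Set
\[
Y_k=\sum_{0\leq i\leq T_k-T_{k+1}}\big(\Lambda^ke^{\gamma X_{k,i}}V(T_{k+1}+i-1)\big)^\theta+1_{\{\text{block $k$ is not short}\}}(\Lambda^k\nu_k^2)^{-\theta}.
\]
The $Y_k$ have a common law. Each depends only on the increments of $X$ on its block and on $g^\dagger$ over $[T_{k+1}-2,T_k+1]$. Minkowski's inequality given $X$, together with Lemmas~\ref{lem-radial} and~\ref{lem-lateral} and (G1), gives $\E[Y_k^{p/\theta}]<\infty$.

Call $k$ \emph{spoiled} if, for some $l\geq0$,
\begin{equation}\label{eq-spoil}
Y_{k+l}>(M'\Lambda^{(1-\zeta)l})^\theta .
\end{equation}
Suppose that $k$ is neither short nor spoiled. Paths through the middle of the strip show that the two boundary arcs over $(-\infty,T_k-1]$ have size
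\[
\preceq\sum_{l\geq0}\Lambda^{-\theta(k+l)}Y_{k+l}\preceq(M'\Lambda^{-k})^\theta .
\]
These arcs have length at least $(\Lambda^{-k}/M')^{1/2}$. Hence the level $k+k_0$ is clear, for a suitable $M$, where $k_0$ is fixed with $\Lambda^{k_0}\geq M'M_1^2$. It remains to show that, for large $M'$, at most $0.89n$ levels are short or spoiled, with the required probability.

\medskip\noindent\textit{Step 3: counting spoiled levels.} Let $k_1$ be the first spoiled level in $[1,n]$, and let $l_1$ be a witness in~\eqref{eq-spoil}. Given $(k_i,l_i)$, find the first block after $k_i+l_i$ which is not short. Let $k_{i+1}\leq n$ be the first spoiled level after that block, if there is one, with witness $l_{i+1}$. The number of levels which are spoiled but not short is at most $\sum_i(l_i+2)$. So we must bound the probability that $\sum_i(l_i+2)\geq0.88n$.

Fix a possible sequence $(k_i,l_i)$. The blocks $k_i+l_i$ are separated by blocks which are not short, so the parts of $g^\dagger$ on which the $Y_{k_i+l_i}$ depend are at distance at least $\tau-3$. Apply Lemma~\ref{lem-decouple}(i) given $X$. Then use the independence of the blocks of $X$, Jensen's inequality and Markov's inequality. This shows that the sequence occurs with probability at most $\prod_i\ep_{M'}\Lambda^{-\xi l_i}$, where $\ep_{M'}\to0$ as $M'\to\infty$.

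For the sequences in question, $\Lambda^{-0.44n}\prod_i\Lambda^{(l_i+2)/2}\geq1$. Multiplying by this factor and summing over all sequences gives the bound
\[
\Lambda^{-0.44n}\Big(1+\ep_{M'}\sum_{l\geq0}\Lambda^{1-(\xi-1/2)l}\Big)^n\leq2^n\Lambda^{-0.44n}
\]
for large $M'$. For large $\Lambda$ this proves the lemma.
\end{proof}

\section{Diameter sums near sparse sets}\label{sec-sparse}

From now on we are in the setting of Theorem~\ref{thm-main}. We first localize. Every point of $\C$ lies in a bead $\Omega$ of some integer $s_0$. Fix such a bead and a closed disc $O\subset\Omega\setminus\{0\}$. Countably many such choices cover $\C\setminus\{0\}$, and our aim is to show that $\Phi$ is conformal inside $O$.

Let $f_0:\cS\to\Phi(\Omega)$ be the map provided by the hypothesis at time $s_0$. We replace $\Phi$ on $\Omega$ by $f_0^{-1}\circ\Phi$, and change $\wt\eta$ and $\wt\mu$ accordingly. Then $\wt\mu$ is an LQG measure, so Section~\ref{sec-area} applies to both $\mu$ and $\wt\mu$. The hypothesis still holds for those beads of rational times $s\geq s_0$ which lie in $\Omega$, and we will use no others.

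\begin{prop}\label{prop-sparse}
Almost surely the following holds. Let $E_j\subset\eta^{-1}(O)$ be sets such that one of the sequences $(\eta(E_j))$ and $(\wt\eta(E_j))$ is sparse. Then $E_j$ has a finite cover $\mathcal J_j$ with
\[
\sum_{J\in\mathcal J_j}\diam\eta(J)\,\diam\wt\eta(J)\longrightarrow0\qquad\text{as }j\to\infty .
\]
\end{prop}
\begin{proof}
Let $\ep=2^{-n}$. All times below lie in a bounded random interval. Almost surely, for large $n$, both $L$ and $R$ oscillate by at most $n\sqrt\ep$ on each subinterval of length $4\ep$. We will cover $\eta^{-1}(O)$ by compact sets $J_s$, indexed by some of the times $s\in\ep\Z$, with the following properties. Here $s'=s+2\ep$.
\begin{enumerate}[(i)]
\item $J_s$ is a union of at most $n^2+1$ intervals of length at most $4\ep$. The first contains $[s+\ep,s']$, and its image meets the images of all the others.
\item Apart from finitely many points, $\partial\eta(J_s)$ is covered by at most $4n^2+2$ arcs of length at most $n\sqrt\ep$. Each is an arc of the type in Lemma~\ref{lem-crude}, for the wedge at time $s$ or $s'$.
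\end{enumerate}
In the thick case, (P2) shows that $J_s=[s,s']$ works. In the thin case the boundary of $\eta([s,s'])$ passes through infinitely many beads, so we attach the small ones to it.

\medskip\noindent\textit{Step 1: the sets $J_s$ in the thin case.} Call a bead interval \emph{long} if its length exceeds $2\ep$. Let $\mathcal L_s$ be the union of the long bead intervals of $s$. This set decreases as $s$ increases. For small $\ep$, each $t\in\eta^{-1}(O)$ therefore lies in $\mathcal L_s\setminus\mathcal L_{s+\ep}$ for some $s\geq s_0$ in $\ep\Z$. Let $[u,v]$ be the long bead interval of $s$ containing $t$. It is not a bead interval of $s+\ep$, so $u<s+\ep$, and $v>s'$ because it is long. Define $J_s$ to be the closure of $[u,v]\setminus\mathcal L_{s'}$. Then $t\in J_s$ and $[u,s']\subset J_s$.

Let $\sigma_0=s'$, and let $\sigma_{i+1}$ be the first cut time of $s'$ after $\sigma_i+2\ep$. The vectors $(Z_{\sigma_i}-Z_{\sigma_{i+1}})/\sqrt\ep$ are i.i.d., have positive coordinates, and have a law which does not depend on $\ep$. So, except with probability $e^{-cn^2}$, both coordinates of $Z$ drop by more than $n\sqrt\ep$ between $s'$ and $\sigma_{n^2}$. By Borel--Cantelli we may assume this for all $s$. Then $\sigma_{n^2}$ is a cut time of $s$, so $v\leq\sigma_{n^2}$.

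Only the last bead interval in $[\sigma_i,\sigma_{i+1}]$ can be long. Hence $J_s$ consists of $[u,s']$ and at most $n^2$ intervals of length at most $4\ep$, each starting at some $\sigma_i<v$. For $i\geq1$, such a $\sigma_i$ is a cut time of $s'$ but not of $s$. It is therefore $L$- or $R$-related to a time in $[u,s']$. This proves (i).

\medskip\noindent\textit{Step 2: the boundary in the thin case.} Let $x\in\partial\eta(J_s)$, and suppose that $x$ is not the image of $v$ or of an endpoint of a component of $J_s$. By (P1), $x=\eta(t)=\eta(t')$ for a related pair with $t\in J_s$ and $t'\notin J_s$. Say they are $L$-related.

They cannot both be at least $s'$. Otherwise an endpoint of $J_s$, which is a cut time of $s'$, would lie between them and so be $L$-related to both. In the same way $t'>v$ is impossible, since $v$ is a cut time of $s$. Two cases remain.
\begin{itemize}
\item If $t'<u$, then $x$ is on the left side of the bead $\eta([u,v])$ of $s$, at length $L_u-L_t$ from its first point. By (i), such points lie in $n^2+1$ arcs of length at most $n\sqrt\ep$.
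\item If $t<s'$ and $t'$ is in a long bead interval of $s'$ inside $[u,v]$, then $x$ is on the left side of that bead, at length $L_{s'}-L_t\leq n\sqrt\ep$ from $\eta(s')$. There are at most $n^2$ such beads.
\end{itemize}
This proves (ii).

\medskip\noindent\textit{Step 3: diameters.} We argue in either embedding, with $m$ and $K$ defined using the corresponding measure. Fix a rational $\zeta\in(0,1/4)$. By Lemma~\ref{lem-crude} and Borel--Cantelli, for large $n$ all the arcs in (ii) have size at most $\ep^{\theta(1-\zeta)}$.

Let $P$ be the image of some $J_s$. By (i) it is connected, and its diameter tends to $0$ with $\ep$, uniformly in $s$. Choose a dyadic $r$ with $\frac18\diam P\leq r<\frac14\diam P$, and a point $y_P$ on the outer boundary of $P$. For each $z\in B_{r/2}(y_P)$, that boundary meets every circle about $z$ with radius in $[r/2,r]$. Lemma~\ref{lem-koebe} and (ii) then give, for large $n$,
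\begin{equation}\label{eq-light}
m(z,r)\leq\ep^{1-2\zeta}\qquad\text{for all }z\in B_{r/2}(y_P).
\end{equation}
In particular, $r\preceq\ep^{\theta/2}$ by~\eqref{eq-m-lower}.

Fix $z$ and $r$. All sets $P$ with this value of $r$ and with $z\in B_{r/2}(y_P)$ lie in $B_{20r}(z)$. They contain the images of the non-overlapping intervals $[s+\ep,s']$, each of mass $\ep$. By~\eqref{eq-light}, their number is at most $\ep^{-2\zeta}K(z,r)$. Integrate over $z$, apply H\"older's inequality and~\eqref{eq-K}, and sum over dyadic $r\geq\ep$. The $O(1/\ep)$ sets with $r<\ep$ are bounded trivially. For any subset $A$ of the image of $\eta^{-1}(O)$, we obtain
\[
\sum_{P\cap A\neq\emptyset}(\diam P)^2\preceq\ep+\ep^{-3\zeta}\,|B_{\ep^{\theta/3}}(A)|^{1-1/p_0}.
\]

Let $c$ and $\rho_j$ be as in the definition of sparseness, and take the largest dyadic $\ep\leq\rho_j^{3/\theta}$. Let $\mathcal J_j$ consist of the sets $J_s$ which meet $E_j$. The sum of their squared diameters is $O(\ep^{-3\zeta})$ in both embeddings. In the embedding where the sequence is sparse, it is $O(\ep^{c'-3\zeta})$ for some $c'>0$ independent of $\zeta$. Take $\zeta<c'/6$ and apply the Cauchy--Schwarz inequality.
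\end{proof}

\section{The porosity argument}\label{sec-porous}

In this section we cover the times outside a few sparse sets by intervals which are well shaped in both embeddings, and then prove Theorem~\ref{thm-main}.

\subsection{Available levels}\label{sec-available}

The constants are deterministic and are chosen in the following order. Take $M_0$ and $c_0$ from Lemma~\ref{lem-regular} with $\delta=1/1000$. Take $\Lambda=2^\lambda$ large enough for Lemma~\ref{lem-clear} and for Proposition~\ref{prop-porous} below; the latter requirement depends only on $M_0$ and $c_0$. Take $M_1\geq2\Lambda M_0^2(8c_0)^{-1/\theta}$ large enough for Lemma~\ref{lem-available}. Take $M$ from Lemma~\ref{lem-clear}, and $M_2$ with $M_2^\theta>800M$. Put $M_3=\Lambda M_0^2M_2$.

The \emph{range} of level $k$ is the set of $x$ with $\Lambda^{-k-1}<M_02^{-x}\leq\Lambda^{-k}$, an interval of length $\lambda$. Suppose that such an $x$ is rich at some point, with intervals $I_1,\dots,I_4$. Each ball of radius $c_0r$ in the definition has mass at least $(8c_0)^{1/\theta}m(z',r)$. Hence
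\begin{equation}\label{eq-four}
|I_i|\geq2\Lambda^{-k}/M_1\qquad\text{and}\qquad\max I_4-\min I_1\leq\Lambda^{-k}.
\end{equation}

Fix a large $n$, and call the elements of $\Lambda^{-n}\Z$ \emph{grid times}. For $t\in\eta^{-1}(O)$, let $t^+$ be the first grid time at or after $t$. A level $k\in[n/100,99n/100]$ is \emph{available} for $t$ if all of the following hold, where $\wt m$ is defined using $\wt\mu$.
\begin{enumerate}[(a)]
\item At least half of the range of $k$ is rich at $\eta(t)$.
\item There are $\wt z$ and $\wt r$ with $|\wt z-\wt\eta(t)|\leq\wt r/4$, $\wt m(\wt z,\wt r)\geq M_2\Lambda^{-k}$ and $\wt\mu(B_{20\wt r}(\wt z))\leq M_3\Lambda^{-k}$.
\item The level $k$ is clear for the wedge given by the hypothesis at time $t^+$.
\item Both $L$ and $R$ oscillate by at most $M_1\Lambda^{-k/2}$ on $[t^+,t^++\Lambda^{-k}]$.
\end{enumerate}

\begin{lem}\label{lem-available}
Almost surely there are three sequences of subsets of $\eta^{-1}(O)$, each with sparse image under $\eta$ or under $\wt\eta$, such that for large $n$ every $t$ outside the $n$th sets has at least $0.06n$ available levels.
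\end{lem}
\begin{proof}
Apply Lemma~\ref{lem-regular} to $\mu$ and to $\wt\mu$, with $n\lambda$ in place of $n$. Outside the two exceptional sets, (a) fails for at most $2\delta n$ levels. Condition (b) holds as soon as some $x$ with $M_0M_2\Lambda^{-k}\leq2^{-x}<M_0M_2\Lambda^{1-k}$ is regular at $\wt\eta(t)$. So it fails for at most $\delta n$ levels.

Next use Lemma~\ref{lem-clear}, Markov's inequality and Borel--Cantelli. In the thin case, every grid time in a bounded interval has at least $n/10$ clear levels for large $n$. In the thick case, this is true of all but $\Lambda^{0.61n}$ of them. The times $t$ for which $t^+$ is an exception have sparse image by Lemma~\ref{lem-few-times}.

For (d), fix a grid time $s$. Let $G_j$ be $\Lambda^{j/2}$ times the oscillation of $Z$ on $[s+\Lambda^{-j-1},s+\Lambda^{-j}]$. These variables are i.i.d.\ with Gaussian tails, and
\[
\sum_{k=1}^n\Lambda^{k/2}\operatorname*{osc}_{[s,s+\Lambda^{-k}]}Z\leq\sum_{k=1}^n\sum_{j\geq k}\Lambda^{-(j-k)/2}G_j .
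\]
By Chernoff's bound, the right side is at most $C(\Lambda)n$ except with probability $\Lambda^{-2n}$. If $M_1\geq100C(\Lambda)$, then a.s.\ for large $n$ and all $t$, (d) fails for at most $n/100$ levels.

The restriction on $k$ removes at most $n/50+2$ levels. At least $0.067n-2$ levels remain.
\end{proof}

\subsection{Round intervals}

Consider intervals $I$ which meet $\eta^{-1}(O)$ and either have grid endpoints or are bead intervals of a grid time. Such an $I$ is \emph{$k$-round} if $\Lambda^{-k}/M_1\leq|I|\leq\Lambda^{-k}$ and if, in each of the two embeddings, its image $P$ is such that $B_{4\diam P}(P)$ has mass at most $M_3\Lambda^{-k}$. For given $n$ and $k$ there are finitely many $k$-round intervals.

\begin{lem}\label{lem-pair}
Let $n$ be large. Suppose that some $x$ in the range of $k$ is rich at a point of $O$, with intervals $I_1,\dots,I_4$. If $k$ is available for a time $t_1\in I_1$ and for a time $t_3\in I_3$, then $t_3$ lies in a $k$-round interval.
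\end{lem}
\begin{proof}
For large $n$ the grid spacing is at most $\Lambda^{-k}/M_1$. So by~\eqref{eq-four}, $t_1^+<\min I_3$ and $t_3^+<\max I_4$.

In the thick case take $I=[t_1^+,t_3^+]$. By (P2), (c) and (d), the boundary of $\wt\eta(I)$ is covered by four arcs of size at most $M\Lambda^{-\theta k}$.

In the thin case take $I=I_3$. The interior of $\eta(I_3)$ is a bead of $t_w$, and $t_w\leq t_1^+<\min I_3$, so it is also a bead of $t_1^+$. By~\eqref{eq-four} and (c), its two sides have size at most $M\Lambda^{-\theta k}$.

In both cases $t_3\in I$, and $|I|$ is in the required range. The condition on $\eta(I)$ holds because $\eta(I)\subset B_{r/4}(z'+r)$ and $\mu(B_{20r}(z'))\leq\Lambda^{-k}$.

Now take $(\wt z,\wt r)$ from (b) for $t_3$. Since $M_2^\theta>800M$, Lemma~\ref{lem-koebe} gives a circle about $\wt z$, with radius in $[\wt r/2,\wt r]$, which misses $\partial\wt\eta(I)$. Suppose that this circle were in the interior of $\wt\eta(I)$. The curve could not cross it outside $I$, and it tends to $\infty$ in both directions, so the whole disc would be filled during $I$. This would give $|I|\geq\wt m(\wt z,\wt r)>\Lambda^{-k}$, which is false. So the circle misses the connected set $\wt\eta(I)$. Thus $\wt\eta(I)\subset B_{\wt r}(\wt z)$, and (b) gives the condition on $\wt\eta(I)$.
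\end{proof}

\begin{prop}\label{prop-porous}
Let $S_n$ be the set of $t\in\eta^{-1}(O)$ which have at least $0.06n$ available levels, but lie in a $k$-round interval for fewer than $n/100$ of these levels $k$. If $\lambda$ is large enough, depending only on $M_0$ and $c_0$, then a.s.\ the sequence $\eta(S_n)$ is sparse.
\end{prop}
\begin{proof}
For $t\in S_n$, let $\mathcal K(t)$ be the set of available levels $k$ such that $t$ lies in no $k$-round interval. It has at least $n/20$ elements. Fix one of the at most $2^n$ possible values $\mathcal K$, and put
\[
A=\eta(\{t\in S_n:\mathcal K(t)=\mathcal K\}).
\]

Let $z\in A$ and $k\in\mathcal K$, and let $x$ in the range of $k$ be rich at $z$, with radius $r$. The two open balls of radius $c_0r$ in $\eta(I_1)$ and $\eta(I_3)$ are visited only during $I_1$ and $I_3$, respectively. By Lemma~\ref{lem-pair} they cannot both meet $A$. So $B_{2r}(z)$ contains a ball of radius $c_0r$ disjoint from $A$.

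By (a), the set of such $x$ has measure at least $n\lambda/40$. For each of them, $2^{-x}$ is within a factor $M_0$ of $\mu(B_r(z))$. So one radius accounts for a set of $x$ of measure at most $2\log_2M_0$. Each $z\in A$ thus has holes at no fewer than $n\lambda/(80\log_2M_0)$ dyadic radii. By (G1), these radii lie between $\rho_n:=\Lambda^{-Cn}$ and $1$.

Let $\mathcal Q$ be the family of Whitney squares of $\C\setminus\overline A$ which meet $B_2(A)$. The center of a hole at radius $r$ lies in a square of $\mathcal Q$ with side comparable to $r$. So there are $C_1,c_1>0$, depending only on $M_0$ and $c_0$, such that the dilated squares $C_1Q$ satisfy
\[
\psi:=\sum_{Q\in\mathcal Q}1_{C_1Q}\geq c_1n\lambda\qquad\text{on }B_{\rho_n}(A).
\]
The squares are disjoint, so $\int\psi\phi\preceq\int_{\bigcup Q}\phi^*$ for $\phi\geq0$, where $\phi^*$ is the Hardy--Littlewood maximal function. By duality, $\|\psi\|_u\leq C_2u\,|\bigcup Q|^{1/u}$ for all $u\geq2$, with $C_2=C_2(C_1)$. Markov's inequality with $u=c_1n\lambda/(2C_2)$ gives
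\[
|B_{\rho_n}(A)|\preceq2^{-c_2n\lambda},\qquad c_2=c_1/(2C_2).
\]
If $\lambda>2/c_2$, summing over $\mathcal K$ gives $|B_{\rho_n}(\eta(S_n))|\preceq2^{-n}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

\textit{Step 1: bounded overlap.} For $k\in[n/100,n]$, let $\mathcal I_k$ be a minimal family of $k$-round intervals with the same union as the family of all of them. No time lies in more than two intervals of $\mathcal I_k$. Write $d_I=\diam\eta(I)$ and $\wt d_I=\diam\wt\eta(I)$. These tend to $0$ uniformly as $n\to\infty$.

For each $I\in\mathcal I_k$ take a ball of radius $d_I$ centered in $\eta(I)$. Suppose that several of these balls share a point, and let $I$ be the one with the largest $d_I$. Then all the corresponding segments lie in $B_{4d_I}(\eta(I))$. Comparing masses shows that there are at most $2M_1M_3$ of them. The same holds for $\wt\eta$. Consequently, if $B_{3\rho}(z)\subset O$ and $n$ is large,
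\begin{equation}\label{eq-squares}
\sum d_I^2\preceq\rho^2\qquad\text{and}\qquad\sum\wt d_I^{\,2}\preceq|\Phi(B_{3\rho}(z))| .
\end{equation}
Both sums run over the $I\in\mathcal I_k$ for which $\eta(I)$ meets $\overline{B_{2\rho}(z)}$, and the constants are deterministic.

\medskip\noindent\textit{Step 2: quasiconformality.} By Lemma~\ref{lem-available} and Proposition~\ref{prop-porous}, each $t\in\eta^{-1}(O)$ outside four exceptional sets lies in an interval of $\mathcal I_k$ for at least $n/100$ values of $k$. By Proposition~\ref{prop-sparse}, the exceptional sets have a cover $\mathcal J$ with $\sum_{J\in\mathcal J}d_J\wt d_J\to0$ as $n\to\infty$.

Let $u\in[\rho,2\rho]$. The projection of $\Phi(\partial B_u(z))$ onto a suitable line is an interval of length at least $\diam\Phi(B_\rho(z))$. Each point of this interval is covered either by the projection of some $\wt\eta(J)$, or by the projections of at least $n/100$ sets $\wt\eta(I)$. Hence
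\[
\diam\Phi(B_\rho(z))\leq\frac{100}n\sum_k\sum_{I\in\mathcal I_k}\wt d_I\,1_{\{\eta(I)\cap\partial B_u(z)\neq\emptyset\}}+\sum_{J\in\mathcal J}\wt d_J\,1_{\{\eta(J)\cap\partial B_u(z)\neq\emptyset\}} .
\]
Integrate over $u$. The indicators integrate to at most $d_I$ and $d_J$. Apply the Cauchy--Schwarz inequality and~\eqref{eq-squares} for each $k$, and let $n\to\infty$. We obtain
\begin{equation}\label{eq-qc}
\big(\diam\Phi(B_\rho(z))\big)^2\leq C\,|\Phi(B_{3\rho}(z))|\qquad\text{whenever }B_{3\rho}(z)\subset O .
\end{equation}

The mollification of $\Phi$ at scale $\rho$ has gradient $O(\rho^{-1}\diam\Phi(B_\rho(z)))$ at $z$. By~\eqref{eq-qc} and Fubini's theorem, these gradients are locally bounded in $L^2$ as $\rho\to0$. So $\Phi\in W^{1,2}_{\rm loc}$ inside $O$. By the Gehring--Lehto theorem, $\Phi$ is differentiable almost everywhere~\cite{LV}. At such points, letting $\rho\to0$ in~\eqref{eq-qc} gives $\|D\Phi\|^2\leq C'\det D\Phi$. Thus $\Phi$ is quasiconformal inside $O$.

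\medskip\noindent\textit{Step 3: conclusion.} By Proposition~\ref{prop-rigid}, $\gamma=\gamma_0$ and $\Phi$ is conformal inside $O$. Returning to the original coordinates, $\Phi$ is a homeomorphism of $\C$ which is conformal off the origin. It is therefore complex affine.

For each rational $s$, the wedge in the hypothesis now has the same area measure as the future of $(h,\eta)$ at time $s$, up to the choice of embedding. The weight can be read from the law of this measure. In the thin case it is given by the index $\alpha$ of the bead areas. In the thick case it is given by the linear growth rate $\gamma\mathfrak a$ of $\log\mu_g([x,x+1]\times[1,2])$. So $W=2-\gamma^2/2$. The two wedges then have the same law and the same area measure, and by (G2) they are the same quantum surface. In particular their boundary lengths agree, so $Z$ is the boundary length process of $(h,\eta)$. \qed

\end{document}
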